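\documentclass[11pt]{article}
\usepackage{a4wide}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\abs}[1]{\lvert #1 \rvert}
\newcommand{\norm}[1]{\lVert #1 \rVert}
\newcommand{\sca}[1]{\langle #1 \rangle}
\newcommand{\tq}{\,\vert\,}
\DeclareMathOperator{\bary}{bar}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\cov}{Cov}
\DeclareMathOperator{\var}{Var}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\title{A dimension-free remainder in the functional Santal\'o inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\begin{abstract}
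We add to the functional Santal\'o inequality a remainder term which is linear in the relative entropy to the Gaussian extremizers, with a constant independent of the dimension. This gives stability estimates of optimal order for the Blaschke-Santal\'o inequality, in symmetric difference and in Banach-Mazur distance, with no symmetry assumption.
\end{abstract}

\section{Introduction}
Throughout, $\sca{\cdot,\cdot}$ and $\abs{\cdot}$ are the Euclidean product and norm of $\R^n$, $D$ is the unit ball and $v_n$ its volume. Unless otherwise stated, $c$ and $C$ are positive universal constants whose values may change from line to line. Given a function $f\geq 0$ with $0<\int f<\infty$, we write $\bar f=f/\int f$, and we call $\bary(f)$ the mean of this density when it exists. The polar of a set $K$ is $K^\circ=\{y \tq \sca{x,y}\leq 1 \text{ for all } x\in K\}$. By the Blaschke-Santal\'o inequality, $\vol_n(K)\vol_n(K^\circ)\leq v_n^2$ for convex bodies with centroid $0$. The following functional version is due to Ball~\cite{ball} for even functions, to Artstein, Klartag and Milman~\cite{akm} when the centered function is log-concave, and to Lehec~\cite{lehec} in general.

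\begin{theorem}[Lehec]
\label{lehec}
Suppose that two Borel functions $f,g\colon\R^n\to\R_+$ satisfy
\begin{equation}
\label{duality}
f(x)g(y)\leq \e^{-\sca{x,y}} \qquad \text{for all } x,y\in\R^n,
\end{equation}
and that one of them has barycenter $0$. Then $\int f\int g\leq(2\pi)^n$.
\end{theorem}

Let $\gamma_\Sigma$ be the centered Gaussian density with covariance $\Sigma$, and let $\gamma=\gamma_I$. Suitable multiples of $\gamma_\Sigma$ and $\gamma_{\Sigma^{-1}}$ give equality, and one would like the deficit
\[ \delta=\delta(f,g)=\log\frac{(2\pi)^n}{\int f\int g} \]
to control the distance to such a pair. Barthe, B\"or\"oczky and Fradelizi~\cite{bbf} bounded the $L^1$ distance by $C_n\delta^{1/(32n^2)}$ for log-concave functions (they allow more general duality relations and use another center), and they conjectured that the exponent can be made independent of $n$. For origin-symmetric convex bodies, B\"or\"oczky, Patsalos and Saroglou~\cite{bps} recently reached the optimal exponent $1/2$, with a constant depending on $n$. We write $H(p\tq q)=\int p\log(p/q)$ for the relative entropy, and we measure the distance to the extremizers by
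\[ \cE(f,g)=\inf_{\Sigma>0}\bigl\{H(\bar f\tq\gamma_\Sigma)+H(\bar g\tq\gamma_{\Sigma^{-1}})\bigr\}. \]
Our result is the following.

\begin{theorem}
\label{thm}
There is a universal constant $c>0$ such that, if $f$ and $g$ are as in Theorem~\ref{lehec} and have positive integrals, then
\begin{equation}
\label{general}
\int_{\R^n} f\int_{\R^n} g\leq(2\pi)^n\exp\bigl(-c\min\{\cE(f,g),1\}\bigr).
\end{equation}
If moreover $f$ and $g$ are log-concave, then
\begin{equation}
\label{logconcave}
\int_{\R^n} f\int_{\R^n} g\leq(2\pi)^n\exp\bigl(-c\,\cE(f,g)\bigr).
\end{equation}
\end{theorem}

By Pinsker's inequality, under the sole hypotheses of Theorem~\ref{lehec} there is a matrix $\Sigma$ with
\begin{equation}
\label{L1}
\norm{\bar f-\gamma_\Sigma}_{L^1}+\norm{\bar g-\gamma_{\Sigma^{-1}}}_{L^1}\leq C\sqrt{\delta}.
\end{equation}
Examples in Section~\ref{sec-bm} show that the linear dependence on $\cE$ is optimal, and that the minimum in \eqref{general} cannot be removed. We do not determine the best value of $c$.

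Inequality \eqref{general} and the two corollaries below rest on classical results only. For \eqref{logconcave} we also use the recent solution of the Kannan-Lov\'asz-Simonovits (KLS) conjecture~\cite{bkl,bk}. Some input of this kind is to be expected: applied to the function $\phi_K$ below, and combined with the Bourgain-Milman inequality, \eqref{logconcave} gives a universal bound on isotropic constants.

The first corollary extends the estimate of~\cite{bps} to non-symmetric and non-convex bodies, and makes its constant universal. It sharpens an inequality of Lutwak~\cite{lutwak}. By a star body we mean a compact neighborhood of $0$ which is star-shaped about $0$.

\begin{corollary}
\label{star}
Let $S\subset\R^n$ be a star body such that $S$ or $S^\circ$ has centroid $0$. Let $\alpha(S)$ be the infimum of $\vol_n(S\triangle E)/\vol_n(S)$ over centered ellipsoids $E$ of the same volume as $S$. Then
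\[ \vol_n(S)\vol_n(S^\circ)\leq\bigl(1-c\,\alpha(S)^2\bigr)v_n^2 . \]
\end{corollary}
\begin{proof}
Write $\norm{\cdot}_S$ for the gauge of $S$ and put $\phi_S=\exp(-\frac12\norm{\cdot}_S^2)$. As in~\cite{lehec}, the pair $(\phi_S,\phi_{S^\circ})$ meets the hypotheses of Theorem~\ref{lehec}, and its deficit is
\begin{equation}
\label{deltaS}
\delta=\log\frac{v_n^2}{\vol_n(S)\vol_n(S^\circ)} .
\end{equation}
Let $\sigma$ be the uniform probability on the sphere. The image of $\bar\phi_S$ under $x\mapsto x/\abs x$ has density $v_n\norm{\cdot}_S^{-n}/\vol_n(S)$ with respect to $\sigma$, and it does not change when $S$ is dilated. Take $\Sigma$ as in \eqref{L1}, and let $E$ be the dilate of $\Sigma^{1/2}D$ having the volume of $S$. Since taking images decreases the $L^1$ distance,
\[ \frac{\vol_n(S\triangle E)}{\vol_n(S)}=\frac{v_n}{\vol_n(S)}\int\bigl\lvert\norm{x}_S^{-n}-\norm{x}_E^{-n}\bigr\rvert\,d\sigma\leq\norm{\bar\phi_S-\gamma_\Sigma}_{L^1}\leq C\sqrt\delta . \]
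As $\alpha(S)\leq2$, the claim follows.
\end{proof}

The second corollary gives the exact modulus of stability for the Banach-Mazur distance.

\begin{corollary}
\label{bm}
For $n\geq2$ there are $\delta_n,C_n>0$ with the following property. Let $K\subset\R^n$ be a convex body with $0$ in its interior, such that $K$ or $K^\circ$ has centroid $0$. If its deficit \eqref{deltaS} is at most $\delta_n$, then $E\subset K\subset(1+C_n\omega_n(\delta))E$ for some centered ellipsoid $E$, where
\[ \omega_2(\delta)=\sqrt\delta,\qquad \omega_3(\delta)=\sqrt{\delta\log(1/\delta)},\qquad \omega_n(\delta)=\delta^{2/(n+1)}\quad(n\geq4). \]
In every dimension the order of $\omega_n$ is optimal, even among symmetric bodies.
\end{corollary}

After work of B\"or\"oczky~\cite{boroczky} and of Ball and B\"or\"oczky~\cite{bb}, the best exponent known was $1/(n+1)$, for symmetric bodies~\cite{bps}. The symmetric planar case is due to Ivaki~\cite{ivaki}. The exponent $2/(n+1)$ is the one suggested by truncated balls in~\cite{boroczky}, and the same three moduli were found by Fuglede~\cite{fuglede} for the isoperimetric inequality.

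\section{Main results}
A random vector $X$ is called log-concave if it has a log-concave density $p$, and isotropic if $\E X=0$ and $\cov X=I$. We put $h(X)=-\int p\log p$ and $H(X\tq\gamma)=H(p\tq\gamma)$. The quantity
\[ \cN(X)=\tfrac12\log\det(2\pi\e\cov X)-h(X) \]
is the relative entropy of $X$ with respect to the Gaussian of the same mean and covariance. Set
\[ \Delta(X,Y)=n\log(2\pi)-h(X)-h(Y)+\sup\E\sca{X-\E X,Y-\E Y}, \]
where the supremum runs over all couplings. It is invariant under translations and under $(X,Y)\mapsto(TX,(T^{-1})^{t}Y)$ for invertible $T$. For centered vectors,
\[ \Delta(X,Y)=H(X\tq\gamma)+H(Y\tq\gamma)-\tfrac12W_2(X,Y)^2 \]
is the deficit in Fathi's symmetrized Talagrand inequality~\cite{fathi}. Finally let $\ell(x)=x-1-\log x$.

\begin{theorem}
\label{main}
Let $X,Y$ be log-concave random vectors in $\R^n$, and let $\lambda_1,\dots,\lambda_n$ be the square roots of the eigenvalues of $\cov(X)\cov(Y)$. Then
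\begin{equation}
\label{main-ineq}
\Delta(X,Y)\leq\cN(X)+\cN(Y)+\sum_{i=1}^n\ell(\lambda_i)\leq C\,\Delta(X,Y).
\end{equation}
\end{theorem}
For Talagrand's original inequality, stability under a spectral gap assumption was obtained by Mikulincer~\cite{mikulincer}. Our proof of Theorem~\ref{main} needs the KLS theorem only when $\Delta(X,Y)$ exceeds a small universal constant.

We first show how Theorem~\ref{thm} follows, starting with four remarks.

(a) Let $X,Y$ have densities $\bar f,\bar g$ and finite second moment matrices $S_X=\E X\otimes X$ and $S_Y=\E Y\otimes Y$. Minimizing $\frac12\tr(\Sigma^{-1}S_X+\Sigma S_Y)$ shows that the infimum defining $\cE$ is attained, and that
\begin{equation}
\label{Eformula}
\cE(f,g)=n\log(2\pi)-h(X)-h(Y)+\tr\bigl(S_X^{1/2}S_YS_X^{1/2}\bigr)^{1/2}.
\end{equation}
Replacing $(f,g)$ by $(f\circ T,g\circ(T^{-1})^t)$ preserves \eqref{duality}, $\delta$ and $\cE$.

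(b) Suppose that $f,g$ are log-concave and satisfy \eqref{duality}. In every coupling we have $\E\sca{X,Y}\leq-\E\log f(X)-\E\log g(Y)=h(X)+h(Y)-\log(\int f\int g)$. Hence
\begin{equation}
\label{link}
\Delta(X,Y)\leq\delta(f,g)-\sca{\bary(f),\bary(g)}.
\end{equation}

(c) Suppose that \eqref{duality} holds and that $a=\bary(g)$ exists. Then $f\e^{\sca{a,\cdot}}$ and $g(a+\cdot)$ also satisfy \eqref{duality}, and the second one is centered (this shift is used in~\cite{lehec}). Theorem~\ref{lehec} gives
\begin{equation}
\label{tilt}
\int\e^{\sca{a,x}}\bar f(x)\,dx\leq\e^{\delta(f,g)}.
\end{equation}
By the equivalence of moments and the Paley-Zygmund inequality, there is a universal $c_1\in(0,\frac1{10})$ such that $\PP(\xi\geq c_1)\geq c_1$ for every isotropic log-concave real variable $\xi$. Also $\e^x-1-x\geq\frac13\min(x^2,\abs x)$ on $\R$. So if $\delta$ is small, $r\geq0$, and $\xi$ is any centered real variable,
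\begin{equation}
\label{smalltilt}
\PP(\abs\xi\geq c_1)\geq c_1\ \text{ and }\ \E\e^{r\xi}\leq\e^\delta\quad\Longrightarrow\quad r\leq C\sqrt\delta.
\end{equation}

(d) If $X,Y$ are log-concave and $\cov Y=I$, then $H(X\tq\gamma)=\cN(X)+\frac12\sum\ell(\lambda_i^2)+\frac12\abs{\E X}^2$. When $\Delta(X,Y)$ is small enough, \eqref{main-ineq} forces $\frac12\leq\lambda_i^2\leq2$, so that $\ell(\lambda_i^2)\leq C\ell(\lambda_i)$. In that case
\begin{equation}
\label{position}
\cov X\leq2I\quad\text{and}\quad H(X\tq\gamma)+H(Y\tq\gamma)\leq C\Delta(X,Y)+\tfrac12\abs{\E X}^2+\tfrac12\abs{\E Y}^2 .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm}]
By symmetry we may take $\bary(f)=0$. For \eqref{general} it is enough to show that $\cE(f,g)\leq C\delta$ whenever $\delta=\delta(f,g)$ is below a small universal constant $\delta_0$.

Let $G(y)=\inf_x\e^{-\sca{x,y}}/f(x)$ and $F(x)=\inf_y\e^{-\sca{x,y}}/G(y)$. These functions are log-concave, they satisfy \eqref{duality}, and $F\geq f$, $G\geq g$. Theorem~\ref{lehec} applied to $(f,G)$ gives $\int G\leq\e^\delta\int g$. After a linear change of variables, $\bar G$ has covariance $I$. Put
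\[ a=\bary(G),\qquad F_1=F\e^{\sca{a,\cdot}},\qquad G_1=G(a+\cdot). \]
By Jensen's inequality and Theorem~\ref{lehec} applied to $(F_1,G_1)$,
\begin{equation}
\label{chain}
\int f\leq\int f\e^{\sca{a,\cdot}}\leq\int F_1\leq\e^\delta\int f .
\end{equation}
In particular $\delta(F_1,G_1)\leq\delta$. The density $\bar G_1$ is isotropic, so \eqref{tilt} for the pair $(G_1,F_1)$ and \eqref{smalltilt} give $\abs{\bary(F_1)}\leq C\sqrt\delta$. Let $X_1$ have density $\bar F_1$. By \eqref{link} and \eqref{position}, we have $\cov X_1\leq2I$ and $H(X_1\tq\gamma)\leq C\delta$.

Next we bound $a$, assuming that it is not $0$. Let $\Omega=\{x\tq\sca{a,x}\leq-\abs a\}$. By \eqref{chain}, the function $\bar f\e^{\sca{a,\cdot}}$ is at most $\e^\delta\bar F_1$ and has integral at least $1$. Using Pinsker's inequality we get
\[ \int_\Omega\bar f\geq\int_\Omega\bar f\e^{\sca{a,\cdot}}\geq1-\e^\delta\int_{\Omega^c}\bar F_1\geq\int_\Omega\gamma-C\sqrt\delta\geq\frac1{10}. \]
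Thus \eqref{smalltilt} applies to $\xi=\sca{a,\cdot}/\abs a$ under $\bar f$, and $\abs a\leq C\sqrt\delta$.

By Borell's lemma, $\E\exp(c\abs{\sca{X_1,u}})\leq C$ for all unit vectors $u$. Since $\abs a$ and $\abs{\E X_1}$ are $O(\sqrt\delta)$, Taylor's formula gives
\[ \E\,\e^{-\sca{a,X_1}}=1+O(\delta),\qquad \E\bigl[\sca{X_1,u}\e^{-\sca{a,X_1}}\bigr]=O(\sqrt\delta), \]
with universal constants. Therefore $\int F\leq\e^{C\delta}\int f$ and $\abs{\bary(F)}\leq C\sqrt\delta$. We can now apply \eqref{link} and \eqref{position} to $(F,G)$, whose deficit is at most $\delta$, and we obtain
\[ H(\bar F\tq\gamma)+H(\bar G\tq\gamma)\leq C\delta . \]

It remains to return to $f$ and $g$. From $\bar f\leq\e^{C\delta}\bar F$ we get $\bar f\leq2\bar F$ and $\norm{\bar f-\bar F}_{L^1}\leq C\delta$. The function $\eta(x)=x\log x-x+1$ satisfies
\[ \eta(x)\leq C\bigl(\eta(y)+\abs{x-y}\bigr)\qquad\text{for }0\leq x\leq2y. \]
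Indeed, if $y\leq4$ then $\eta(x)\leq(x-1)^2\leq16\eta(y)+8\abs{x-y}$, and if $y\geq4$ then $\eta(x)\leq\eta(2y)\leq C\eta(y)$. Taking $x=\bar f/\gamma$, $y=\bar F/\gamma$ and integrating against $\gamma$ yields $H(\bar f\tq\gamma)\leq C\delta$. The same argument applies to $g$, which proves \eqref{general}.

For \eqref{logconcave}, only the case $\delta\geq\delta_0$ is left. Let $X,Y$ have densities $\bar f,\bar g$. We may assume that $X$ is isotropic, and we now put $a=\E Y$. By \eqref{tilt} we have $c_1\e^{c_1\abs a}\leq\e^\delta$, so $\abs a\leq C\delta$. The triangle inequality for the nuclear norm of $n\times(n+1)$ matrices gives $\tr(\cov Y+a\otimes a)^{1/2}\leq\tr(\cov Y)^{1/2}+\abs a$. Hence, by \eqref{Eformula}, \eqref{main-ineq} and \eqref{link},
\[ \cE(f,g)\leq\cN(X)+\cN(Y)+\sum_i\ell(\lambda_i)+\abs a\leq C\delta . \qedhere \]
\end{proof}

The proof of Theorem~\ref{main} uses the F\"ollmer process, which is a time change of Eldan's stochastic localization. The facts we now recall are standard, see~\cite{lehec-entropy,em,kl}. Let $X$ be centered with log-concave density $p$, and let $(B_t)_{t\in[0,1]}$ be a standard Brownian motion with natural filtration $(\cF_t)$. There is an adapted process $X_t=B_t+\int_0^tu_r\,dr$ such that $X_1$ has density $p$. We identify $X_1$ with $X$. Given $X$, the process is a Brownian bridge from $0$ to $X$, and
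\begin{equation}
\label{follmer}
u_t=\frac{\E[X\tq\cF_t]-X_t}{1-t},\qquad \E u_t=0,\qquad H(X\tq\gamma)=\frac12\,\E\int_0^1\abs{u_t}^2\,dt .
\end{equation}
From now on $s$ and $t$ are related by $s=t/(1-t)$, so that $ds=dt/(1-t)^2$. The vector $\theta_s=X_t/(1-t)$ has the form $sX+\sqrt s\,Z$ with $Z$ an independent standard Gaussian. Given $\cF_t$, the density of $X$ is proportional to $p(x)\exp(\sca{\theta_s,x}-s\abs x^2/2)$. Call $m_s$ its mean and $A_s$ its covariance, and put $M_s=\E A_s$. Then $m_s$ is a smooth function of $\theta_s$ with Jacobian matrix $A_s$, and
\begin{equation}
\label{localization}
0\leq A_s\leq\frac1sI,\qquad dm_s=\frac{A_s\,dB_t}{1-t},\qquad \frac{d}{ds}M_s=-\E A_s^2 .
\end{equation}
With $\norm\cdot$ the Hilbert-Schmidt norm, define
\[ v(s)=\E\norm{A_s-M_s}^2,\qquad J(X)=\int_0^\infty s\,v(s)\,ds . \]
The next lemma is the key step. It relies on the time reversal coupling of Courtade, Fathi and Mikulincer~\cite{cfm}, in the simplified form given by Lehec~\cite{lehec-stoch}. These papers use the coupling to prove the inequality, and~\cite{cfm} also derives the equality cases. What we add is an estimate of the term that is lost.

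\begin{lemma}
\label{reversal}
If $X$ and $Y$ are centered and log-concave, then $J(X)\leq8\Delta(X,Y)$.
\end{lemma}
\begin{proof}
Realize $Y$ by the F\"ollmer process driven by $\hat B_t=B_1-B_{1-t}$, with drift $\hat u$. Let $\cG_t$ be generated by the increments of $B$ after time $t$. It is independent of $\cF_t$, and $\hat u_{1-r}$ is $\cG_t$-measurable for $r\geq t$. Put $w_t=u_t-\hat u_{1-t}$. Then $X-Y=\int_0^1w_t\,dt$, and $\E\abs{w_t}^2=\E\abs{u_t}^2+\E\abs{\hat u_{1-t}}^2$. By \eqref{follmer},
\begin{equation}
\label{hardy}
2\Delta(X,Y)\geq\E\Bigl[\int_0^1\abs{w_t}^2dt-\Bigl\lvert\int_0^1w_t\,dt\Bigr\rvert^2\Bigr]=\int_0^1\E\Bigl\lvert\int_t^1(w_r-w_t)\,dr\Bigr\rvert^2\frac{dt}{(1-t)^2}.
\end{equation}
The equality holds for every $w\in L^2[0,1]$, as one sees by differentiating $(1-t)^{-1}\abs{\int_t^1w}^2$.

Fix $t\in(0,1)$ and let
\[ U=X-m_s=B_1-B_t+\int_t^1(u_r-u_t)\,dr,\qquad V=\E[U\tq\cG_t]. \]
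The integral $\int_t^1(w_r-w_t)\,dr$ differs from $U$ by a $\cG_t$-measurable vector, so its second moment is at least $\E\abs{U-V}^2$. The vector $V$ is independent of $\cF_t$, and $Q=\E V\otimes V$ satisfies $Q\leq M_s\leq I/s$. We have
\[ A_s-Q=\E\bigl[(U-V)\otimes U+V\otimes(U-V)\bigm\vert\cF_t\bigr]. \]
Apply conditionally to each term the inequality $\norm{\E\,\xi\otimes\zeta}^2\leq\norm{\E\,\zeta\otimes\zeta}_{\mathrm{op}}\,\E\abs\xi^2$. Since $A_s$ and $Q$ are at most $I/s$, this gives $\norm{A_s-Q}^2\leq\frac4s\E[\abs{U-V}^2\tq\cF_t]$. The matrix $Q$ is deterministic, hence
\[ s\,v(s)\leq s\,\E\norm{A_s-Q}^2\leq4\,\E\abs{U-V}^2 . \]
Inserting this in \eqref{hardy} gives $2\Delta(X,Y)\geq J(X)/4$.
\end{proof}

\section{Proof of Theorem~\ref{main}}
Let $C_P(X)$ be the best constant in the inequality $\var\varphi(X)\leq C_P(X)\,\E\abs{\nabla\varphi(X)}^2$ for locally Lipschitz $\varphi$. We begin by turning $J$ into an entropy by means of a Poincar\'e inequality, an idea used for the Shannon-Stam inequality by Ball and Nguyen~\cite{bn} and by Eldan and Mikulincer~\cite{em}.

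\begin{lemma}
\label{poincare}
Let $X$ be isotropic and log-concave, with $C_P(X)\leq\kappa$. Then
\[ \frac{I}{1+\kappa s}\leq M_s\leq\frac{I}{1+s}\qquad\text{and}\qquad H(X\tq\gamma)\leq\frac32\kappa^2J(X). \]
\end{lemma}
\begin{proof}
Note that $\kappa\geq1$ and $C_P(\theta_s)\leq s(1+\kappa s)$. For a unit vector $z$, let $y(s)=1-\sca{M_sz,z}=\var\sca{m_s,z}$. By \eqref{localization},
\[ y(s)\leq s(1+\kappa s)\,\E\abs{A_sz}^2=s(1+\kappa s)\,y'(s). \]
So $y(s)(1+\kappa s)/s$ is non-decreasing, and its limit is at most $\kappa$ because $y\leq1$. This is the lower bound on $M_s$.

The vector $X_t=\theta_s/(1+s)$ is the best linear estimator of $X$ from $\theta_s$, with error covariance $I/(1+s)$. Hence $R_s=I/(1+s)-M_s$ is the covariance of $m_s-X_t=(1-t)u_t$, and in particular $R_s\geq0$. Let $\rho(s)=\tr R_s$. By \eqref{follmer}, $2H(X\tq\gamma)=\int_0^\infty\rho(s)\,ds$. As $X_t$ is also the best linear approximation of $m_s$, the Poincar\'e inequality gives
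\[ \rho(s)\leq\E\abs{m_s-M_s\theta_s}^2\leq s(1+\kappa s)\,v(s), \]
and therefore
\begin{equation}
\label{early}
\int_0^\infty\frac{\rho(s)}{1+\kappa s}\,ds\leq J(X).
\end{equation}
Next, \eqref{localization} gives $\rho'=v-\tr\bigl[R_s\bigl(M_s+\frac{I}{1+s}\bigr)\bigr]$. Using the lower bound on $M_s$,
\[ (s\rho)'\leq s\,v+\frac{\rho}{1+s}-\frac{s\rho}{1+\kappa s}. \]
We integrate, using $s\rho\geq0$, the bound $\frac1{1+s}\leq\frac\kappa{1+\kappa s}$ and \eqref{early}, and we find
\[ \int_0^\infty\frac{s\rho(s)}{1+\kappa s}\,ds\leq(1+\kappa)J(X). \]
Multiplying by $\kappa$ and adding \eqref{early} yields $\int_0^\infty\rho\leq(1+\kappa+\kappa^2)J(X)\leq3\kappa^2J(X)$.
\end{proof}

The KLS theorem asserts that $C_P(X)\leq C$ for every isotropic log-concave $X$ in every dimension. It is proved by Bizeul, Klartag and Lehec~\cite[Theorem~1.1]{bkl}, building on a criterion of Song and Zhang, and also in~\cite{bk}. When $J(X)$ is small we can do without it.

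\begin{lemma}
\label{gap}
There are universal constants $\varepsilon_0,\kappa_0>0$ such that $C_P(X)\leq\kappa_0$ for every isotropic log-concave $X$ with $J(X)\leq\varepsilon_0$.
\end{lemma}
\begin{proof}
By a theorem of E.~Milman~\cite[Theorem~5.5]{milman} and Cheeger's inequality, a log-concave law at total variation distance at most $\frac12$ from $\gamma$ has Poincar\'e constant at most a universal $\kappa_0$. By Pinsker's inequality, it is thus enough to show that $H(X\tq\gamma)\leq\frac12$. Take $\varepsilon_0=1/(4\kappa_0^2)$.

Let $p_r$ be the density of $X+\sqrt r\,Z$, and let $\beta(r)$ be the sum of the variances of the entries of $\nabla^2\log p_r$ under $p_r$. For $r=1/s$ we have $\nabla^2\log p_r(\theta_s/s)=s^2A_s-sI$, so that
\[ J(X)=\int_0^\infty r\,\beta(r)\,dr . \]
This expression is invariant under dilations of $X$. Hence the isotropic log-concave vector $X^\tau=(X+\sqrt\tau Z)/\sqrt{1+\tau}$ satisfies $J(X^\tau)=\int_\tau^\infty(r-\tau)\beta(r)\,dr\leq\varepsilon_0$. By Lemma~\ref{poincare}, if $H(X^\tau\tq\gamma)\leq\frac12$ then $H(X^\tau\tq\gamma)\leq\frac38$. But the entropy along the Ornstein-Uhlenbeck flow is continuous on $[0,\infty)$ and tends to $0$. So $H(X^\tau\tq\gamma)\leq\frac38$ for all $\tau\geq0$.
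\end{proof}

One more coupling is needed to handle the large $\lambda_i$.

\begin{lemma}
\label{coupling}
Let $\xi,\zeta$ be isotropic log-concave vectors in $\R^k$ with Poincar\'e constants at most $\kappa$. They can be coupled so that $\E\,\xi_i\zeta_i\geq b$ for every $i$, where $b=(4+16\kappa)^{-2}$.
\end{lemma}
\begin{proof}
Let $\tau=1/(1+4\kappa)$, realize $\xi$ by its F\"ollmer process, and put $Z=B_\tau/\sqrt\tau$. By \eqref{localization},
\[ P:=\E\,\xi\otimes Z=\frac1{\sqrt\tau}\int_0^\tau(1+s)M_s\,dt . \]
For $t\leq\tau$ we have $\kappa s\leq\frac14$, so Lemma~\ref{poincare} gives $\frac45\sqrt\tau\,I\leq P\leq\sqrt\tau\,I$. Define $Z'$ and $P'$ in the same way from $\zeta$. Then $\sca{Pe_i,P'e_i}\geq\tau(1-\frac25-\frac1{25})\geq\tau/2$.

Now take $(Z,Z')$ jointly Gaussian with $\E Z\otimes Z'=rI$. Given this pair, draw $\xi$ and $\zeta$ independently from their conditional laws given $Z$ and $Z'$ respectively. Expanding $\E[\xi_i\tq Z]$ and $\E[\zeta_i\tq Z']$ in Hermite polynomials, we get $\E\,\xi_i\zeta_i\geq r\sca{Pe_i,P'e_i}-r^2\geq r\tau/2-r^2$. Choose $r=\tau/4$.
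\end{proof}

We can now prove Theorem~\ref{main}. Write $\Delta=\Delta(X,Y)$. By invariance we may assume that $Y$ is isotropic and that $X=\mathrm{diag}(\lambda_i)\,\xi$ with $\xi$ isotropic. With $d=\cN(X)+\cN(Y)=H(\xi\tq\gamma)+H(Y\tq\gamma)$, we have
\begin{equation}
\label{diag}
\Delta=d+\sup\sum_{i=1}^n\bigl(\lambda_i\,\E\,\xi_iY_i-1-\log\lambda_i\bigr).
\end{equation}
Since $\E\,\xi_iY_i\leq1$, this proves the first inequality in \eqref{main-ineq}.

By Lemma~\ref{reversal} and the invariance and symmetry of $\Delta$, both $J(\xi)$ and $J(Y)$ are at most $8\Delta$. The Poincar\'e constants of $\xi$ and $Y$ are bounded by a universal $\kappa$: by Lemma~\ref{gap} if $8\Delta\leq\varepsilon_0$, and by the KLS theorem otherwise. Lemma~\ref{poincare} then gives
\begin{equation}
\label{dbound}
d\leq24\kappa^2\Delta .
\end{equation}

Let $b$ be as in Lemma~\ref{coupling}, and fix a universal $L\geq1$ such that $b\lambda-1-\log\lambda\geq b\lambda/2$ for $\lambda>L$. Couple first the coordinates of $\xi$ and $Y$ for which $\lambda_i>L$, by applying Lemma~\ref{coupling} to the corresponding marginals. Conditionally on these coordinates, couple the remaining ones of each vector with one and the same standard Gaussian vector, optimally for the quadratic cost. By Talagrand's inequality $W_2(\cdot,\gamma)^2\leq2H(\cdot\tq\gamma)$~\cite{talagrand} and the chain rule for entropy, the two mean costs are at most $2H(\xi\tq\gamma)$ and $2H(Y\tq\gamma)$. Hence
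\[ \sum_{\lambda_i\leq L}(1-\E\,\xi_iY_i)=\frac12\sum_{\lambda_i\leq L}\E(\xi_i-Y_i)^2\leq2d, \]
and each term on the left is non-negative. Using this coupling in \eqref{diag}, we obtain
\[ \Delta\geq\frac b2\sum_{\lambda_i>L}\lambda_i+\sum_{\lambda_i\leq L}\ell(\lambda_i)-2Ld\geq\frac b2\sum_{i=1}^n\ell(\lambda_i)-2Ld . \]
Together with \eqref{dbound}, this completes the proof. \qed

\section{Proof of Corollary~\ref{bm} and examples}
\label{sec-bm}
In this section constants may depend on $n$. By Theorem~\ref{thm}, after a linear change of variables, $H(\bar\phi_K\tq\gamma)+H(\bar\phi_{K^\circ}\tq\gamma)\leq C\delta$. Project radially as in the proof of Corollary~\ref{star}, and then dilate $K$ so that $\vol_n(K)=v_n$. Since relative entropy dominates the squared Hellinger distance,
\[ \int\bigl(\norm x_K^{-n/2}-1\bigr)^2d\sigma+\int\bigl(\e^{\delta/2}\norm x_{K^\circ}^{-n/2}-1\bigr)^2d\sigma\leq C\delta . \]
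In particular $\vol_n(K\triangle D)\leq C\sqrt\delta$. By convexity, for small $\delta$ both gauges lie between $\frac12$ and $2$ on the sphere. Put
\[ \Phi(x)=\tfrac12\bigl(\norm x_K^2-\abs x^2\bigr),\qquad\Psi(x)=\tfrac12\bigl(\norm x_{K^\circ}^2-\abs x^2\bigr). \]
Then $\int(\Phi^2+\Psi^2)\,d\sigma\leq C\delta$. Expanding $\int(1+2\Phi)^{-n/2}d\sigma=1$ and $\int(1+2\Psi)^{-n/2}d\sigma=\e^{-\delta}$ to second order, we get
\begin{equation}
\label{mean}
\int(\Phi+\Psi)\,d\sigma\leq C\delta .
\end{equation}

For a convex function $\varphi$, let $e_\varphi(z)=\min_x\{\varphi(x)+\frac12\abs{x-z}^2\}$ be its Moreau envelope. It is convex, its gradient is $1$-Lipschitz, and $e_\varphi+e_{\varphi^*}=\frac12\abs\cdot^2$, where $\varphi^*$ is the Legendre transform. Take $\varphi=\frac12\norm\cdot_K^2$, so that $\varphi^*=\frac12\norm\cdot_{K^\circ}^2$, and let $\Theta(z)=e_\varphi(2z)-\abs z^2$. This function is positively $2$-homogeneous, its gradient is $2$-Lipschitz, and
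\[ \Theta(z)=\min_x\bigl\{\Phi(x)+\abs{x-z}^2\bigr\},\qquad-\Theta(z)=\min_x\bigl\{\Psi(x)+\abs{x-z}^2\bigr\}. \]
Thus $\Phi(x)\geq\Theta(x+y)-\abs y^2\geq\Theta(x)+\sca{\nabla\Theta(x),y}-2\abs y^2$ for every $y$, and similarly for $\Psi$. Optimizing in $y$,
\begin{equation}
\label{sandwich}
\Phi\geq\Theta+\tfrac18\abs{\nabla\Theta}^2,\qquad\Psi\geq-\Theta+\tfrac18\abs{\nabla\Theta}^2 .
\end{equation}
On the sphere $\abs{\nabla\Theta}^2=4\Theta^2+\abs{\nabla_S\Theta}^2$, where $\nabla_S$ is the spherical gradient. Let $\Theta=\sum_k\Theta_k$ be the expansion in spherical harmonics. By \eqref{mean} and \eqref{sandwich}, $\sum_k(1+k)^2\norm{\Theta_k}_{L^2(\sigma)}^2\leq C\delta$.

Let $(P_t)$ be the heat semigroup of the sphere. The spherical Laplacian of $\Theta$ is bounded by $C$, so $\norm{\Theta-P_t\Theta}_\infty\leq Ct$. Moreover $\norm{\Theta_k}_\infty^2\leq C(1+k)^{n-2}\norm{\Theta_k}_{L^2(\sigma)}^2$, and the $k$-th eigenvalue is at least $k^2$. By Cauchy-Schwarz,
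\[ \norm\Theta_\infty\leq Ct+C\sqrt\delta\,\Bigl(\sum_{k\geq0}(1+k)^{n-4}\e^{-2tk^2}\Bigr)^{1/2}. \]
For small $t$ the sum is of order $1$ if $n=2$, of order $\log(1/t)$ if $n=3$, and of order $t^{-(n-3)/2}$ if $n\geq4$. Choosing $t=\delta$ in the first two cases and $t=\delta^{2/(n+1)}$ in the third gives $\norm\Theta_\infty\leq\varepsilon:=C\omega_n(\delta)$. By \eqref{sandwich}, $\Phi$ and $\Psi$ are at least $-\varepsilon$ on the sphere. So both $K$ and $K^\circ$ lie in $(1-2\varepsilon)^{-1/2}D$, that is,
\[ (1-2\varepsilon)^{1/2}D\subset K\subset(1-2\varepsilon)^{-1/2}D . \]
This proves the inclusion in Corollary~\ref{bm}.

\medskip
We turn to optimality. Let $\Phi$ be a smooth even function on the sphere, extended by $2$-homogeneity, with $\norm{\nabla^2\Phi}_{\mathrm{op}}\leq\frac12$. Then $\abs x^2+2\Phi(x)=\norm x_K^2$ defines a symmetric convex body $K$. The function $\frac12\norm\cdot_K^2$ is $\frac12$-strongly convex, and bounding its Legendre transform accordingly gives $\Phi+\Psi\leq\abs{\nabla\Phi}^2$. Since $(1+2x)^{-n/2}\geq\e^{-nx}$, Jensen's inequality yields
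\[ \delta\leq n\int\abs{\nabla\Phi}^2d\sigma . \]
On the other hand, if $E\subset K\subset(1+\varepsilon)E$ with $\varepsilon\leq1$, then on the sphere $\Phi$ is uniformly within $C\varepsilon$ of a quadratic form. All norms on quadratic forms being equivalent, this implies $\norm\Phi_\infty\leq C(\varepsilon+\norm\Phi_{L^1(\sigma)})$. In the following examples $r$ tends to $0$, and $\Phi$ is given on the sphere.
\begin{itemize}
\item For $n\geq4$ take $\Phi=c\,r^2\chi\bigl((1-x_1^2)/r^2\bigr)$, where $\chi$ is smooth with compact support and $\chi(0)=1$. Then $\delta\leq Cr^{n+1}$ and $\varepsilon\geq c\,r^2$.
\item For $n=3$ take $\Phi=c\,r^2\log(r^2+1-x_1^2)$. Then $\delta\leq Cr^4\log(1/r)$ and $\norm\Phi_{L^1(\sigma)}\leq Cr^2$, so $\varepsilon\geq c\,r^2\log(1/r)$.
\item For any $n\geq2$ take $\Phi=r\Phi_0$, where $\Phi_0$ is fixed and is not a quadratic form. Then $\delta\leq Cr^2$, while $\varepsilon\geq c\,r$ and $\alpha(K)\geq c\,r$.
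\end{itemize}
This completes the proof of Corollary~\ref{bm}. The last example also shows that the exponent $2$ in Corollary~\ref{star} is optimal. Since $\cE(\phi_K,\phi_{K^\circ})\geq\frac12\alpha(K)^2$ by Pinsker's inequality, the linear dependence in Theorem~\ref{thm} is optimal for small $\cE$. It is optimal for large $\cE$ as well, because $\delta$ and, by \eqref{Eformula}, $\cE$ are additive under tensor products of even functions.

Finally, \eqref{logconcave} fails without log-concavity. On the line, let $f$ be the indicator function of $[-r,0]\cup[\sqrt{1-r^2},1]$ and let $g(y)=\e^{ry}\mathbf 1_{\{y\leq0\}}$. Then \eqref{duality} holds, $\bary(f)=0$ and $\int f\int g\geq1$, so $\delta\leq\log(2\pi)$. The second moments of $\bar f$ and $\bar g$ are of order $r$ and $r^{-2}$, and the sum of their entropies stays bounded. By \eqref{Eformula}, $\cE(f,g)$ is of order $r^{-1/2}$, which is unbounded as $r\to0$.

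\end{document}
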